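\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate,mathtools,tikz-cd}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{acorollary}[atheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\bHomeo}{\widetilde{\mathrm{Homeo}}}
\newcommand{\hAut}{\mathrm{hAut}}
\newcommand{\Aut}{\mathrm{Aut}}
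\newcommand{\End}{\mathrm{End}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Alg}{\mathsf{Alg}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}

\title[Mapping class groups and arithmetic groups]{Mapping class groups of manifolds with finite fundamental group are central extensions of arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Up to finite groups, the mapping class group of a compact manifold of dimension at least six, with finite fundamental group and arbitrary boundary, is a central extension of an arithmetic group by a free abelian group of explicit rank. Hence it is of finite type. Whenever this rank is positive, we give examples which are not arithmetic, even up to finite groups.
\end{abstract}

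\maketitle

\section{Introduction}

\begin{definition}\qquad
\begin{itemize}
\item A space is of \emph{finite type} if it has a CW-model with finitely many cells per dimension, and a group is of \emph{finite type} if its classifying space is.
\item Two groups are \emph{commensurable up to finite kernel} if they are joined by a zigzag of homomorphisms with finite kernel and image of finite index.
\item For a finite group $\pi$ and a homomorphism $w\colon\pi\to\{\pm1\}$, we write $r(d,\pi,w)$ for the rank of the cokernel of $L_{d+2}(\Z)\to L^s_{d+2}(\Z\pi,w)$.
\end{itemize}
\end{definition}

We write $\Homeo_\partial(M)$ for the group of those homeomorphisms of a compact manifold $M$ that are the identity near $\partial M$, and call $\pi_0\,\Homeo_\partial(M)$ the \emph{mapping class group}. Nothing is assumed about $\partial M$, which may be empty.

\begin{atheorem}\label{thm:A}
Let $M$ be a compact connected topological $d$-manifold with finite fundamental group $\pi$ and orientation character $w$. Suppose that $d\geq6$, or that $d=5$ and $\pi$ is trivial. Then $\pi_0\,\Homeo_\partial(M)$ is commensurable up to finite kernel with a central extension of an arithmetic group by $\Z^{r(d,\pi,w)}$. In particular it is of finite type, and if $r(d,\pi,w)=0$ it is commensurable up to finite kernel with an arithmetic group.
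\end{atheorem}

The condition in the last clause is optimal.

\begin{atheorem}\label{thm:B}
If $d\geq6$ and $r(d,\pi,w)>0$, then there is a closed smooth $d$-manifold with fundamental group $\pi$ and orientation character $w$ whose mapping class group is not commensurable up to finite kernel with any arithmetic group.
\end{atheorem}

\begin{remark}\label{rem:main}\quad
\begin{enumerate}[(i)]
\item The number $r(d,\pi,w)$ is zero if $d$ is odd or $\pi$ is trivial. For trivial $w$, it is the number of non-trivial irreducible real representations of $\pi$ when $d\equiv2\pmod 4$, and the number of those of complex type when $d\equiv0\pmod4$.
\item For closed $1$-connected $M$, Theorem~\ref{thm:A} is due to Sullivan \cite[Theorem 13.3]{Sullivan}. Kupers \cite{Kupers} proved finite type when $M$ and all components of $\partial M$ are $1$-connected, and also when $M$ is $1$-connected, $d\geq7$, and $\pi_2M$ is finite. Bustamante, Krannich, and Kupers \cite{BKK} proved finite type for closed smooth $M$ with finite fundamental group and $d\geq6$. Theorem~\ref{thm:A} answers Question 1.4 of \cite{Kupers} (on arithmeticity) affirmatively, and likewise Question 1.5 (on finite fundamental groups) for $d\geq6$.
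\item\label{rem:variants} Both theorems also hold for diffeomorphisms and PL homeomorphisms, and for pseudoisotopy classes in place of isotopy classes. For pseudoisotopy classes, Theorem~\ref{thm:A} holds for all $d\geq5$ and all finite $\pi$.
\item Triantafillou \cite[Theorem 1]{Tri94} announced that the pseudoisotopy classes of diffeomorphisms of a closed orientable manifold of dimension $\geq5$ with finite fundamental group always form a group commensurable up to finite kernel with an arithmetic one. A gap in her subsequent treatment \cite{Tri95} was pointed out in \cite{BKK}. By Theorem~\ref{thm:B} and (iii) the announced statement is false, already for $d=6$ and $\pi=\Z/2$.
\item Theorem~\ref{thm:B} is a relative of the examples of Krannich and Randal-Williams \cite{KRW}, who used Deligne's central extension \cite{Deligne} to show that the finite kernel is needed in the smooth version of Sullivan's theorem. In the other direction, Mezher's residual finiteness theorem \cite[Theorem A]{Mezher} removes the finite kernel from Theorem~\ref{thm:A} when $M$ is $2$-connected and smoothable.
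\item The proof of Theorem~\ref{thm:A} has two main new steps. One is the arithmeticity of homotopy automorphisms relative to an arbitrary subcomplex (Corollary~\ref{cor:haut}). This was known for $1$-connected pairs \cite{EspicSaleh,Kupers} and in the absolute case \cite{Sullivan,Tri95}. The other shows that the difference between isotopy and pseudoisotopy, which can be infinite, is governed by an algebraic cohomology class. Our use of determinants to control Whitehead torsion follows \cite{BKK}, and signatures of covers are used to control the $L$-groups in \cite{Tri94,BKK}.
\end{enumerate}
\end{remark}

Together with the results of \cite{BKK} on higher homotopy groups, Theorem~\ref{thm:A} extends \cite[Theorem A]{BKK} and \cite[Corollary B]{Kupers} to arbitrary boundaries.

\begin{acorollary}\label{cor:C}
Let $M$ be a compact connected smooth manifold of even dimension $\geq6$ with finite fundamental group. Then $B\Homeo_\partial(M)$, $B\mathrm{Diff}_\partial(M)$, and all their homotopy groups are of finite type.
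\end{acorollary}

\subsection{Open questions}
We do not settle the following two cases. In the first, the only missing input is Theorem~\ref{thm:HW}.

\begin{question}
Does Theorem~\ref{thm:A} hold for $d=5$ and non-trivial finite $\pi$?
\end{question}

\begin{question}
Does Corollary~\ref{cor:C} hold in odd dimensions $\geq7$, as expected in \cite{BKK} for closed manifolds?
\end{question}

\tableofcontents

\section{Algebraic groups and arithmetic homomorphisms}

Algebraic groups are linear and defined over $\Q$. We identify them with their functors of points on the category $\Alg$ of finitely generated commutative $\Q$-algebras. A \emph{vector group} is a functor $R\mapsto V\otimes R$ with $V$ a finite-dimensional $\Q$-vector space. Vector groups are exactly the commutative unipotent groups, and morphisms between them are linear.

\begin{definition}
A homomorphism $\Gamma\to\mathbf G(\Q)$ is \emph{arithmetic} if its kernel is finite and its image is an arithmetic subgroup.
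\end{definition}

For a vector group, the second condition says that the image is a lattice: it is finitely generated and spans. Arithmetic subgroups are preserved by intersection with closed subgroups and by surjective morphisms, and they are virtually torsion-free and of finite type \cite{Serre}.

\subsection{Extensions}

\begin{lemma}[{\cite[Corollary 2.16]{Kupers}}]\label{lem:borel}
Let $1\to\mathbf N\to\mathbf E\to\mathbf P\to1$ be an exact sequence of algebraic groups with $\mathbf N$ unipotent. Suppose that a short exact sequence of groups maps to its sequence of $\Q$-points. If the two outer maps are arithmetic, then so is the middle one.
\end{lemma}

\begin{lemma}\label{lem:represent}
Let $1\to\mathbf N\to\mathbf E\to\mathbf P\to1$ be a sequence of functors from $\Alg$ to groups which is exact on every object. If $\mathbf N$ and $\mathbf P$ are algebraic groups, then so is $\mathbf E$. If they are vector groups and $\mathbf E$ is commutative, then $\mathbf E$ is a vector group.
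\end{lemma}

\begin{proof}
Evaluate on the coordinate ring of $\mathbf P$ and lift the identity. By the Yoneda lemma, the lift is a natural section $s$ of $\mathbf E\to\mathbf P$. Then $(n,p)\mapsto n\,s(p)$ identifies $\mathbf N\times\mathbf P$ with $\mathbf E$ as functors to sets, so $\mathbf E$ is an affine group scheme of finite type. The last claim holds because extensions of unipotent groups are unipotent.
\end{proof}

\subsection{A splitting criterion}
The next lemma is only used for Theorem~\ref{thm:B}.

\begin{lemma}\label{lem:split}
Let $\bH$ be a connected algebraic group, $\bH\to\mathbf S$ a surjection onto an adjoint semisimple group, and $\Gamma\to\bH(\Q)$ a homomorphism with arithmetic image and polycyclic-by-finite kernel. If $\Gamma$ is commensurable up to finite kernel with an arithmetic group, then it has a subgroup $\Gamma'$ for which $\Gamma'\to\mathbf S(\Q)$ is arithmetic.
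\end{lemma}

\begin{proof}
As $\mathbf S$ is a direct factor of the largest adjoint semisimple quotient of $\bH$, we may assume that it is this quotient. Then $\rho\colon\Gamma\to\mathbf S(\Q)$ has arithmetic image and virtually solvable kernel.

Since arithmetic groups are virtually torsion-free, the existence of an arithmetic homomorphism on some subgroup of finite index is invariant under commensurability up to finite kernel. After shrinking $\Gamma$, we thus have an arithmetic homomorphism $\Gamma\to\mathbf G(\Q)$ with $\mathbf G$ connected. Let $\Gamma_{\mathrm{rad}}$ and $\Gamma'$ be the preimages of the radical of $\mathbf G$ and of a semisimple Levi subgroup. Then $\Gamma_{\mathrm{rad}}$ is normal and virtually solvable, and $\Gamma_{\mathrm{rad}}\Gamma'$ has finite index in $\Gamma$.

By Borel's density theorem \cite{BorelDensity}, every virtually solvable normal subgroup of an arithmetic subgroup of a semisimple group is finite. So $\rho(\Gamma_{\mathrm{rad}})$ and $\Gamma'\cap\ker\rho$ are finite, and $\Gamma'$ is as required.
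\end{proof}

\section{Homotopy automorphisms}

We work in the $\infty$-category of spaces, and all constructions on spaces and complexes are derived. We fix a finite group $\pi$. A \emph{$\pi$-space} is a functor from $B\pi$ to spaces.

\subsection{Arithmetic models}
We run Sullivan's induction over the Postnikov tower \cite[\S10]{Sullivan} over all $\Q$-algebras at once, in the spirit of To\"en's schematic homotopy types \cite{Toen}. Algebraicity then follows from naturality.

\begin{definition}
A \emph{model} is a functor $\bY$ from $\Alg$ to pointed connected spaces such that $\pi_1\bY$ is an algebraic group and $\pi_k\bY$ is a vector group for $k\geq2$. An \emph{arithmetic model} of a pointed connected space $Y$ is a model $\bY$ with a pointed map $Y\to\bY(\Q)$ that is arithmetic on all homotopy groups.
\end{definition}

\begin{lemma}\label{lem:fibration}
Let $\mathbf F\to\mathbf E\to\bY$ be a fibre sequence of functors from $\Alg$ to pointed spaces. Suppose that $\bY$ is a model, that $\pi_0\mathbf F$ is an affine scheme of finite type, and that $\pi_k\mathbf F$ is a vector group for $k\geq1$.
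\begin{enumerate}[(1)]
\item The basepoint component $\mathbf E_0$ of $\mathbf E$ is a model.
\item Let $F\to E\to Y$ be a fibre sequence, with $\pi_1F$ abelian, which maps to $\mathbf F(\Q)\to\mathbf E(\Q)\to\bY(\Q)$. Suppose that $\bY$ is an arithmetic model of $Y$, and that $\pi_kF\to\pi_k\mathbf F(\Q)$ is finite-to-one for $k=0$ and arithmetic for $k\geq1$. Then $\mathbf E_0$ is an arithmetic model of the basepoint component of $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
The orbit map $\pi_1\bY\to\pi_0\mathbf F$ is natural, hence a morphism of schemes. So the stabiliser $\mathbf P_1$ of the basepoint is a closed subgroup. Put
\[\mathbf P_k=\ker(\pi_k\bY\to\pi_{k-1}\mathbf F)\ \ (k\geq2),\qquad \mathbf N_k=\mathrm{coker}(\pi_{k+1}\bY\to\pi_k\mathbf F)\ \ (k\geq1),\]
formed objectwise. These are vector groups because the maps are linear. The sequences $1\to\mathbf N_k\to\pi_k\mathbf E\to\mathbf P_k\to1$ are exact on every object, so (1) follows from Lemma~\ref{lem:represent}.

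For (2), define $P_k$ and $N_k$ in the same way from $F\to E\to Y$. Since rationalisation is exact, the maps $N_k\to\mathbf N_k(\Q)$ for $k\geq1$ and $P_k\to\mathbf P_k(\Q)$ for $k\geq2$ are arithmetic. The preimage of $\mathbf P_1(\Q)$ in $\pi_1Y$ permutes the finitely many elements of $\pi_0F$ that lie over the basepoint, so it contains $P_1$ with finite index. Thus $P_1\to\mathbf P_1(\Q)$ is arithmetic too, and Lemma~\ref{lem:borel} applies.
\end{proof}

\subsection{Relative homotopy automorphisms}
Let $A\to X$ be a map of $\pi$-spaces whose underlying spaces are of finite type, with $X$ $1$-connected. Let $X_n$ be the $n$th Postnikov truncation of $X$. Write
\[Y_n=B\hAut^{A/}_\pi(X_n)\]
for the space of those $\pi$-spaces under $A$ which are equivalent to $X_n$.

For $R\in\Alg$ we put $C^*(-;R)=C^*(-;\Q)\otimes R$. Let $\mathcal C(R)$ be the space of $E_\infty$-algebras over $R$ equipped with a $\pi$-action and an equivariant algebra map to $C^*(A;R)$. Extension of scalars makes $\mathcal C$ a functor on $\Alg$.

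\begin{theorem}\label{thm:postnikov}
For each $n\geq1$, the space $Y_n$ has an arithmetic model $\bY_n$ with a natural transformation $\cA\colon\bY_n\to\mathcal C$, such that the composite $Y_n\to\bY_n(\Q)\to\mathcal C(\Q)$ is homotopic to $Z\mapsto C^*(Z;\Q)$.
\end{theorem}

Note that, by naturality, the value of $\cA$ at the basepoint of $\bY_n(R)$ is $C^*(X_n;R)$.

\begin{proof}
We use induction on $n$. As $Y_1$ is contractible, we may take $\bY_1=*$ and $\cA=R$. Let $n\geq2$, and let $P$ be the finitely generated $\Z\pi$-module $\pi_nX$.

First, $R\mapsto B\Aut_{R\pi}(P\otimes R)$ is an arithmetic model of $B\Aut_{\Z\pi}(P)$. Indeed, let $\bar P$ be the quotient of $P$ by its torsion subgroup, which has order $e$ say. The map $\Aut_{\Z\pi}(P)\to\Aut_{\Z\pi}(\bar P)$ has finite kernel. Its image has finite index, because multiplication by $e$ gives a map $\bar P\to P$, by means of which every automorphism of the form $1+e\psi$ lifts.

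By the classification of fibrations with Eilenberg--Mac\,Lane fibre (see e.g.\ \cite{DKS}), $Y_n$ is a component of the space $E$ of triples
\[Z\in Y_{n-1},\qquad P'\in B\Aut_{\Z\pi}(P),\qquad k\in\Omega^\infty\big(C^*(Z,A;P')[n+1]\big)^{h\pi}.\]
Here $k$ is an equivariant map $Z\to K(P',n+1)$ together with a null-homotopy on $A$, and the triple corresponds to the fibre of $k$. Let $\mathbf E(R)$ be the space of triples
\[z\in\bY_{n-1}(R),\qquad Q\in B\Aut_{R\pi}(P\otimes R),\qquad k\in\Omega^\infty\big(\mathcal I(z)\otimes_RQ[n+1]\big)^{h\pi},\]
where $\mathcal I(z)$ is the fibre of $\cA(z)\to C^*(A;R)$. The inductive hypothesis gives a map $E\to\mathbf E(\Q)$, which we use to point $\mathbf E$. The fibres $F$ and $\mathbf F$ of the maps that forget $k$ satisfy
\[\pi_jF=H^{n+1-j}_\pi(X_{n-1},A;P),\qquad\pi_j\mathbf F(R)=\pi_jF\otimes R,\]
and these Borel cohomology groups are finitely generated. By Lemma~\ref{lem:fibration}, $\bY_n=\mathbf E_0$ is an arithmetic model of $Y_n$.

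It remains to define $\cA$. The datum $k$ amounts to an equivariant map $Q^\vee[-n-1]\to\cA(z)$ with a null-homotopy of its composite to $C^*(A;R)$. Set
\[\cA(z,Q,k)=\cA(z)\otimes_{\mathrm{Sym}_R(Q^\vee[-n-1])}R,\]
which maps to $C^*(A;R)$ by means of the null-homotopy. This is natural in $R$. On the image of $Y_n$, the free algebra is $C^*(K(P',n+1);\Q)$. By the Eilenberg--Moore theorem, the canonical map from the pushout to the cochains on the fibre of $k$ is then an equivalence.
\end{proof}

Suppose from now on that $(X,A)$ is a finite free $\pi$-CW-pair of dimension $\leq d$, and put $B_h=B\hAut^{A/}_\pi(X)$. The map $X\to X_n$ is $(n+1)$-connected, so
\[\Map^{A/}_\pi(X,X)\lra\Map^{A/}_\pi(X,X_n)\simeq\Map^{A/}_\pi(X_n,X_n)\]
is $(n+1-d)$-connected. In particular, $B_h\to Y_{d+2}$ is an isomorphism on $\pi_1$ and $\pi_2$.

\begin{corollary}\label{cor:haut}
Let $(X',A')$ be a finite CW-pair such that $X'$ is connected with finite fundamental group. Then $\pi_0\,\hAut^{A'/}(X')$ is commensurable up to finite kernel with an arithmetic group.
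\end{corollary}

\begin{proof}
Let $X$ be the universal cover of $X'$, with deck group $\pi$, and let $A$ be the preimage of $A'$. The fibre of $B_h\to B\hAut^{A'/}(X')$ is a union of components of $\Map^{A'/}(X',B\pi)$. So it has finitely many components and finite homotopy groups. Now apply Theorem~\ref{thm:postnikov} with $n=d+2$.
\end{proof}

\subsection{The Lefschetz class}\label{sec:lefschetz}
Assume further that $A$ is non-empty, and pick $x_0\in A$. Let $V=H_2(X;\Q)\cong\pi_2X\otimes\Q$, and let
\[W=\big(V\otimes\Q[\pi\setminus\{1\}]\big)_\pi\]
be the coinvariants for the diagonal action, where $\pi$ acts on itself by conjugation. Both $V$ and $W$ are local systems on $B_h$.

The lowest cohomology group of $C^*(X,x_0;\Q)$ is $V^\vee$, in degree $2$. So there is a canonical map $x\colon V^\vee[-2]\to C^*(X;\Q)$, which we do not claim to be $\pi$-equivariant. Let $Q$ be a $\pi$-equivariant module over $C^*(X;\Q)$ that is perfect over $\Q$. Multiplication by $x$ is adjoint to a map $x\colon Q\to Q\otimes V[2]$, and we define
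\[e_Q=\sum_{g\neq1}(g^*\circ x)\otimes g\colon Q\lra Q\otimes W[2].\]
Its trace is a point $\tr(e_Q)$ of $\Omega^\infty W[2]=K(W,2)$.

\begin{definition}
The \emph{Lefschetz class} $c$ is the section $Z\mapsto\tr(e_{C^*(Z;\Q)})$ of the bundle over $B_h$ with fibre $K(W,2)$.
\end{definition}

We also need to keep track of characteristic classes. Let $\mathcal K$ be a finite product of spaces $K(\Z,m)$ with trivial $\pi$-action, and let $\ell\colon X\to\mathcal K$ be an equivariant map. Consider the space of pairs of a point $Z\in B_h$ and an equivariant map $Z\to\mathcal K$ extending $\ell|_A$, and let $B_\ell$ be the component of $(X,\ell)$.

\begin{proposition}\label{prop:model}
There are a model $\bY$ and a pointed map $B_\ell\to\bY(\Q)$ with the following properties.
\begin{enumerate}[(1)]
\item The map is arithmetic on $\pi_1$ and $\pi_2$.
\item The action of $\pi_1B_\ell$ on $H^*(X;\Q)$ extends to an algebraic action of $\pi_1\bY$ which commutes with $\pi$. Hence $W$ is an algebraic representation of $\pi_1\bY$.
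\item The associated bundle over $\bY(R)$ with fibre $K(W\otimes R,2)$ has a section $\mathbf c$, natural in $R$, whose pullback to $B_\ell$ is the Lefschetz class.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $n=d+2$, increased if necessary to be at least every $m$ occurring in $\mathcal K$. Then maps from $X$ and from $X_n$ to $\mathcal K$ are the same. So replacing $X$ by $X_n$ in the definition of $B_\ell$ does not change $\pi_1$ or $\pi_2$.

Let $\mathbf E(R)$ be the space of pairs of a point $z\in\bY_n(R)$ and a lift of $\ell|_A$ along
\[\prod_m\Omega^\infty\big(\cA(z)[m]\big)^{h\pi}\lra\prod_m\Omega^\infty\big(C^*(A;R)[m]\big)^{h\pi}.\]
The fibre of $\mathbf E\to\bY_n$ has $j$th homotopy group $\bigoplus_mH^{m-j}_\pi(X,A;\Z)\otimes R$. Lemma~\ref{lem:fibration} gives (1) for $\bY=\mathbf E_0$. The group $\pi_1\bY(R)$ acts on $H^j(\cA)=H^j(X;\Q)\otimes R$ for $j\leq n$, naturally in $R$. This gives (2).

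For (3), let $\cA$ be the algebra at a point of $\bY(R)$, and let $Q=\tau^{\leq d}\cA$ be its truncation to cohomological degrees $\leq d$. This is a perfect complex with $\pi$-action. Since $H^j(X_n;\Q)=0$ for $d<j\leq d+2$, we also have $Q=\tau^{\leq d+2}\cA$. The point $x_0$ defines an augmentation of $\cA$, and as before it yields a canonical map $x\colon H^2(\cA)[-2]\to\cA$. The product
\[Q\otimes_RH^2(\cA)[-2]\lra\cA\]
has its source in degrees $\leq d+2$, so it factors through $Q$, uniquely up to contractible choice. We can therefore form $e_Q$ by the same formula as above, and we put $\mathbf c=\tr(e_Q)$.

Each $\cA$ is equivalent to a complex extended from $\Q$, so these truncations commute with extension of scalars. Thus $\mathbf c$ is natural in $R$. For $Z\in B_h$, the map $\tau^{\leq d}C^*(Z_n;\Q)\to C^*(Z;\Q)$ is an equivalence that commutes with $x$ and with $\pi$. So $\mathbf c$ pulls back to $c$.
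\end{proof}

\section{Homeomorphisms}

Let $M$ be a compact connected manifold of dimension $d\geq5$ with finite fundamental group $\pi$. We write $\bHomeo_\partial(M)$ for its block homeomorphisms, so that $\pi_0\,\bHomeo_\partial(M)$ is the group of pseudoisotopy classes.

The spaces of embeddings and of block embeddings of a $d$-disc in $M$ are equivalent to the topological frame bundle and the stable frame bundle. Both have finite $\pi_0$ and $\pi_1$. By isotopy extension, removing an open disc thus changes the groups of isotopy and pseudoisotopy classes only up to commensurability up to finite kernel. So we assume $\partial M\neq\varnothing$.

Let $X$ be the universal cover of $M$ and $A$ the preimage of $\partial M$. Then $B_h$ is a finite cover of $B\hAut_\partial(M)$. Let $B$ and $\widetilde B$ be the corresponding connected finite covers of $B\Homeo_\partial(M)$ and $B\bHomeo_\partial(M)$.

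For $0<4i\leq d$, choose $\ell_i\in H^{4i}(B\Top;\Z)$ which is rationally non-zero and primitive. Evaluating these classes on the stable tangent bundle gives $\ell\colon M\to\mathcal K=\prod_{0<4i\leq d}K(\Z,4i)$. Block bundles have stable vertical tangent bundles \cite[Section 2]{HLLRW}, so we obtain maps
\[B\lra\widetilde B\lra B_\ell\lra B_h.\]
We put $\Gamma=\pi_1B$, $\widetilde\Gamma=\pi_1\widetilde B$, and $T=\pi_1B_\ell$. The homomorphism $\Gamma\to\widetilde\Gamma$ is surjective.

\subsection{Surgery theory}
Write $L_m=L^s_m(\Z\pi,w)$. This group is finitely generated, and finite for $m$ odd. For $m$ even, it is rationally isomorphic to the Witt group of $(-1)^{m/2}$-hermitian forms over $\R\pi$ \cite[Chapter 13A]{Wall}, \cite{WallVI}. Let $I_m\subset L_m\otimes\Q$ be the image of $L_m(\Z)\otimes\Q$. It is a line if $4\mid m$ and $w$ is trivial, and zero otherwise. Put $\Lambda_m=(L_m\otimes\Q)/I_m$, so that $\dim\Lambda_{d+2}=r(d,\pi,w)$.

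Let $N$ be a compact manifold of even dimension $m$ with a map to $B\pi$ and a $w$-twisted orientation. Let $\sigma(N)\in L_m\otimes\Q$ be the class of the non-degenerate part of the real intersection form of its $\pi$-cover.

\begin{lemma}\label{lem:signature}\qquad
\begin{enumerate}[(1)]
\item If $N$ is closed, then $\sigma(N)\in I_m$.
\item Let $f\colon N'\to N$ be a degree one normal map which is a simple homotopy equivalence on the boundary. Suppose there is some homeomorphism $\partial N'\cong\partial N$ over $B\pi$ that respects the twisted orientations. Then the surgery obstruction of $f$ is zero in $\Lambda_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The class $\sigma(N)$ is a bordism invariant of closed manifolds. As $\pi$ is finite, the twisted bordism group of $B\pi$ is rationally generated by manifolds whose map to $B\pi$ is constant, and for these (1) is clear. In (2), the obstruction is rationally $\sigma(N')-\sigma(N)$. By Novikov additivity this equals $\sigma(N'\cup_\partial-N)$, so (1) applies.
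\end{proof}

Let $\mathrm S_k$ be the simple structure set of $M\times D^k$ relative to its boundary, and let $\mathrm N_k=\pi_k\Map_*(M/\partial M,\mathrm G/\Top)$. We have the surgery exact sequence \cite{Wall,KS}
\[\mathrm N_{k+1}\lra L_{d+k+1}\lra\mathrm S_k\lra\mathrm N_k\lra L_{d+k}.\]
For $k\geq1$ it is a sequence of finitely generated abelian groups, and $\mathrm S_k$ is the $k$th homotopy group of the fibre of $\widetilde B\to B_h$.

The fibre of $B_\ell\to B_h$ has $k$th homotopy group
\[\mathrm H_k=\bigoplus_{0<4i\leq d}H^{4i-k}(M,\partial M;\Z).\]
The bundle underlying the normal invariant of a structure is the difference of the two stable tangent bundles. So the induced map $\mathrm S_k\to\mathrm H_k$ is, rationally and up to sign, the normal invariant followed by the map $\ell_*\colon\mathrm N_k\to\mathrm H_k$ given by the $\ell_i$.

\begin{lemma}\label{lem:normal}
The map $\ell_*\colon\mathrm N_0\to\mathrm H_0$ is finite-to-one. For $k=1,2$ there is an exact sequence
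\[0\lra\Lambda_{d+k+1}\lra\mathrm S_k\otimes\Q\lra\mathrm H_k\otimes\Q\lra0.\]
\end{lemma}

\begin{proof}
We have $\mathrm N_k\otimes\Q=\bigoplus_{i>0}H^{4i-k}(M,\partial M;\Q)$, and $\ell_*$ is the projection to the summands with $4i\leq d$, up to non-zero scalars. This proves the first claim.

By Lemma~\ref{lem:signature}, the image of $\mathrm N_k\otimes\Q$ in $L_{d+k}\otimes\Q$ lies in $I_{d+k}$. It is all of $I_{d+k}$, since on normal invariants supported in a disc the surgery obstruction is the map $L_{d+k}(\Z)\to L_{d+k}$. So the kernel of $\mathrm S_k\otimes\Q\to\mathrm N_k\otimes\Q$ is $\Lambda_{d+k+1}$.

Now let $k=1,2$. As $\pi$ is finite, duality gives $H^{d-1}(M,\partial M;\Q)=0$. The rational kernel of $\ell_*$ is therefore $H^d(M,\partial M;\Q)$ if $4\mid d+k$, and zero otherwise. It is spanned by normal invariants supported in a disc, and maps isomorphically onto $I_{d+k}$. Hence $\ell_*$ restricts to a rational isomorphism from $\ker(\mathrm N_k\to L_{d+k})$ to $\mathrm H_k$.
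\end{proof}

\begin{proposition}\label{prop:surgery}\qquad
\begin{enumerate}[(1)]
\item The image of $\widetilde\Gamma\to T$ has finite index in the subgroup $T^s$ of simple homotopy equivalences.
\item Let $\widetilde\Pi$ be the fundamental group of the fibre of $\widetilde B\to B_\ell$. There is a $\widetilde\Gamma$-invariant arithmetic homomorphism $\nu\colon\widetilde\Pi\to\Lambda_{d+2}$ which vanishes on the image of $\pi_2B_\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Homeomorphisms are simple, so the image lies in $T^s$. We claim that the orbit of the identity under the action of $T^s$ on $\mathrm S_0$ is finite.

An element of $T^s$ preserves $\ell$ relative to $\partial M$, so by Lemma~\ref{lem:normal} only finitely many normal invariants occur. Suppose $\phi,\psi\in T^s$ have the same one. Then there is a normal cobordism $N'\to M\times I$ between them, and $[\phi]=y\cdot[\psi]$ for its surgery obstruction $y\in L_{d+1}$. The boundary of $N'$ is a copy of $\partial(M\times I)$. This identification is over $B\pi$, because $\phi$ and $\psi$ are maps over $B\pi$ relative to $\partial M$. By Lemma~\ref{lem:signature}, $y$ is zero in $\Lambda_{d+1}$. Since $L_{d+1}$ is finitely generated and $L_{d+1}(\Z)$ acts trivially on topological structure sets, there are only finitely many possibilities for $[\phi]$ once $[\psi]$ is given. This proves the claim.

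So a subgroup of finite index in $T^s$ maps into the image of $\widetilde\Gamma\to\pi_1B_h$. The kernel of $T\to\pi_1B_h$ is the image of $\mathrm H_1$. By Lemma~\ref{lem:normal}, a subgroup of finite index in $\mathrm H_1$ comes from $\mathrm S_1$, so its image in $T$ comes from $\widetilde\Gamma$. This proves (1).

(2) There is an exact sequence $\mathrm S_2\to\mathrm H_2\to\widetilde\Pi\to\mathrm S_1\to\mathrm H_1$. By Lemma~\ref{lem:normal}, $\widetilde\Pi$ maps with finite kernel onto $\ker(\mathrm S_1\to\mathrm H_1)$, and the rationalisation of this kernel is $\Lambda_{d+2}$. This defines $\nu$. It is invariant because the surgery sequence is natural, and $\widetilde\Gamma$ acts trivially on $\pi$ and preserves the orientation of $X$.

The image in $\mathrm S_1$ of an element of $\pi_2B_\ell$ is represented by a self-equivalence of $M\times I$ over $B\pi$ and relative to the boundary. After passing to a multiple, it has the form $y\cdot[\mathrm{id}]$ with $y\in L_{d+2}$. The argument in (1), applied to $M\times I$, shows that $y$ is zero in $\Lambda_{d+2}$.
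\end{proof}

\subsection{Pseudoisotopy theory}
We begin by stating the results we need. Let $\mathrm A(M)$ be the $K$-theory spectrum of compact parametrised spectra over $M$, and let $\Wh(M)$ be the cofibre of the assembly map $M_+\wedge\mathrm A(*)\to\mathrm A(M)$. These form local systems on $B_h$. The constant sphere spectrum defines a section $\chi$ of $\Omega^\infty\mathrm A(M)$.

Let $\mathcal M_m(M)$ be the space of compact $m$-manifolds with a homotopy equivalence to $M$. Let $C(M)$ be the group of \emph{concordances}, that is, homeomorphisms of $M\times I$ that fix $M\times\{0\}\cup\partial M\times I$.

\begin{theorem}[\cite{DWW,WJR,Steimle}]\label{thm:DWW}
For a bundle of compact topological manifolds, the image of $\chi$ in $\Wh$ has a preferred null-homotopy. Comparing these null-homotopies defines the parametrised torsion
\[\tau\colon\mathcal M_m(M)\lra\Omega^{\infty+1}\Wh(M).\]
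It is natural for homeomorphisms of $M$ and compatible with $N\mapsto N\times I$. It restricts to an equivalence on the stable space of $h$-cobordisms, and so induces an isomorphism $\operatorname{colim}_k\pi_0C(M\times I^k)\to\pi_2\Wh(M)$.
\end{theorem}

\begin{theorem}[\cite{HW,Igusa}]\label{thm:HW}
For $d\geq6$ there is an exact sequence
\[\big((\Z/2\oplus\pi_2M)\otimes\Z[\pi\setminus\{1\}]\big)_\pi\lra\pi_0C(M)\lra\Wh_2(\pi)\lra0,\]
which is compatible with stabilisation up to sign.
\end{theorem}

For the topological category, see \cite[Appendix 2]{BLR} and \cite[p.~7]{Hatcher}; further details are in \cite[Section 3]{GalvinNonino}. The group $\Wh_2(\pi)$ is finite, as $K_2(\Z\pi)$ is \cite[Chapter 7]{Kuku}.

The next proposition links these results to the Lefschetz class. It is modelled on Waldhausen's computation of the first relative $K$-group by a trace \cite{Waldhausen}. Related traces appear in the one-parameter fixed point theory of Geoghegan and Nicas \cite{GeogheganNicas}.

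\begin{proposition}\label{prop:trace}
There is a map $\lambda\colon\Wh(M)\to W[2]$ of local systems of spectra on $B_h$ which sends the image of $\chi$ to the Lefschetz class $c$, and is surjective on $\pi_2(-)\otimes\Q$.
\end{proposition}

\begin{proof}
For a rational complex $D$, let $\mathcal E(D)$ be the stable $\infty$-category of perfect rational complexes $Q$ with a map $Q\to Q\otimes D$. The trace extends to a map of spectra $K(\mathcal E(D))\to\mathrm{THH}(\Q;D)\simeq D$, natural in $D$ \cite[Section 4]{HNS}.

For a compact parametrised spectrum $P$ over $M$, let $Q(P)$ be the complex of maps from the pullback of $P$ to $X$ into the constant system $\Q$. It is a $\pi$-equivariant module over $C^*(X;\Q)$. If $P=P_m$ is free on a point $m\in M$, then $Q(P)$ is the space of functions on the fibre of $X$ over $m$. These objects generate, so $Q(P)$ is always perfect over $\Q$. Thus $P\mapsto(Q(P),e_{Q(P)})$ is a contravariant exact functor to $\mathcal E(W[2])$. Applying $K$-theory and the trace gives a map of local systems
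\[\lambda'\colon\mathrm A(M)\lra W[2].\]
It sends $\chi$ to $c$, since $Q(-)$ takes the constant sphere spectrum to $C^*(X;\Q)$.

\smallskip
\noindent\emph{The map $\lambda'$ vanishes on the assembly map.} Let $E\to B_h$ be the universal fibration with fibre $M$, and let $\widetilde E\to E$ be its $\pi$-cover. The groups $\pi_1\mathrm A(*)$ and $\pi_2\mathrm A(*)$ are finite. So homotopy classes of maps of local systems $M_+\wedge\mathrm A(*)\to W[2]$ are given by $H^2(E;W)$, and this group injects into $H^2(\widetilde E;W)$.

The class in question is the trace of $e_{Q(P_m)}$ as $m$ varies over $E$. Over $\widetilde E$, the module $Q(P_m)$ is a sum of rank one modules indexed by $\pi$. Multiplication by $x$ preserves each summand, while $g^*$ permutes the summands without fixed points when $g\neq1$. So $e_{Q(P_m)}$ is a matrix with zero diagonal, and its trace vanishes. A choice of null-homotopy now factors $\lambda'$ through a map $\lambda$ on $\Wh(M)$.

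\smallskip
\noindent\emph{The map $\lambda'$ is rationally surjective on $\pi_2$.} Let $m_0\in M$ be the image of $x_0$, and identify $Q=Q(P_{m_0})$ with the space of functions on $\pi$. An element
\[u\in\pi_1\End(P_{m_0})\cong\pi_1(\Aut(P_{m_0}),\mathrm{id})\]
gives a family of objects over $S^2$, and hence a class $[u]\in\pi_2\mathrm A(M)$. The induced family of complexes is constant, as $Q$ is concentrated in degree $0$. So multiplication by $x$ is a class $\phi(u)\in H^2(S^2;\End(Q)\otimes V)=\End(Q)\otimes V$, and
\[\lambda'[u]=\sum_{g\neq1}\tr\big(g^*\circ\phi(u)\big)\otimes g.\]

Up to sign, $\phi$ is the map on $\pi_1$ of endomorphism spectra induced by the exact functor $P\mapsto(Q(P),x)$ to $\mathcal E(V[2])$. Its image is therefore closed under composition with the operators induced by automorphisms of $P_{m_0}$. These include $(R_h\varphi)(\gamma)=\varphi(\gamma h)$ for $h\in\pi$. A sphere $\alpha\colon S^2\to M$ based at $m_0$ gives the family $s\mapsto P_{\alpha(s)}$, whose value under $\phi$ is the diagonal operator $(D_\alpha\varphi)(\gamma)=\varphi(\gamma)\otimes\gamma\alpha$.

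So $D_\alpha R_h$ lies in the image of $\phi$. We have $(g^*D_\alpha R_h\varphi)(\gamma)=\varphi(g\gamma h)\otimes g\gamma\alpha$, and $\gamma$ contributes to the trace exactly if $g\gamma h=\gamma$. Substituting $\delta=g\gamma$, we find for $h\neq1$ that
\[\sum_{g\neq1}\tr(g^*D_\alpha R_h)\otimes g=\sum_{\delta\in\pi}\delta\alpha\otimes\delta h^{-1}\delta^{-1}=|\pi|\cdot[\alpha\otimes h^{-1}]\in W.\]
These elements span $W$.
\end{proof}

We write $\theta=\lambda_*\tau_*\colon\pi_1\mathcal M_m(M)\to W$. We use the same letter for the composite of $\theta$ with the map on $\pi_1$ induced by any of the forgetful maps to $\mathcal M_d(M)$. Let
\[\Omega=\pi_1\big(\bHomeo_\partial(M)/\Homeo_\partial(M)\big)\]
be the fundamental group of the fibre of $B\to\widetilde B$.

\begin{proposition}\label{prop:pseudo}
For $d\geq6$, there is a $\Gamma$-equivariant projection $p\colon W\to W^-$ onto a subrepresentation such that $p\theta\colon\Omega\to W^-$ is arithmetic.
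\end{proposition}

\begin{proof}
A loop in $\mathcal M_{d+1}(M)$ based at the projection $\mathrm{pr}\colon M\times I\to M$ is given by a homeomorphism $F$ of $M\times I$ and a homotopy from $\mathrm{pr}$ to $\mathrm{pr}\circ F$. Up to homotopy, the latter is determined by its restriction to $M\times\{0\}$. A concordance $F$ therefore determines a loop $[F]$, for which this restriction is constant. Define a $\Gamma$-equivariant homomorphism
\[t\colon\pi_0C(M)\lra W,\qquad t(F)=\theta[F].\]

By Theorem~\ref{thm:HW}, the image of the left-hand group in that theorem has finite index both in $\pi_0C(M)$ and in $\operatorname{colim}_k\pi_0C(M\times I^k)$. By Theorem~\ref{thm:DWW} and Proposition~\ref{prop:trace}, its image in $W$ spans. But the left-hand group is finitely generated of rank $\dim W$. Hence $t$ is arithmetic.

A concordance $F$ restricts on $M\times\{1\}$ to a homeomorphism $f$, and can be viewed as a path of block homeomorphisms from the identity to $f$. This gives a surjective homomorphism $\beta\colon\pi_0C(M)\to\Omega$. Let $\iota$ be the reflection of $M\times I$, and put
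\[\bar F=(f^{-1}\times\mathrm{id}_I)\circ\iota F\iota.\]
The operation $F\mapsto\bar F$ is an involution on concordances. It commutes with conjugation by $\Homeo_\partial(M)$, and $\beta(\bar F)=\beta(F)^{-1}$ since it reverses the path (see \cite[Section 2]{Hatcher}).

The image of $\beta(F)$ in $\pi_1\mathcal M_d(M)$ is given by $f$ and the homotopy $s\mapsto\mathrm{pr}\,F(-,s)$. Let $[f\times I]\in\pi_1\mathcal M_{d+1}(M)$ be its product with $I$, and let $[\iota]$ be given by $\iota$ and the constant homotopy. Then
\[[\bar F]=[f\times I]^{-1}\,[\iota]\,[F]\,[\iota]^{-1}.\]
Indeed, both sides have the same homeomorphism, and on the right the two non-constant homotopies cancel on $M\times\{0\}$. As $W$ is abelian and $\tau$ is compatible with products with $I$, we conclude that
\begin{equation}\label{eq:norm}
\theta\beta(F)=t(F)-t(\bar F).
\end{equation}

In particular $F\mapsto t(\bar F)$ is a homomorphism. Since $t$ is arithmetic, there is a unique linear map $\kappa\colon W\to W$ with $\kappa t(F)=t(\bar F)$, and $\kappa$ is a $\Gamma$-equivariant involution. Let $p=(1-\kappa)/2$, with image $W^-$. By \eqref{eq:norm} we have $p\theta\beta=(1-\kappa)t$, whose image is a lattice in $W^-$.

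If $p\theta\beta(F)=0$, then $t(F)=t(\bar F)$. So $F^2$ and $F\bar F$ differ by an element of the finite group $\ker t$. As $\beta(F\bar F)=1$, the element $\beta(F)$ has finite order. Thus the kernel of $p\theta$ is a torsion subgroup of the polycyclic-by-finite group $\Omega$, and so it is finite.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:A}}\label{sec:proofA}
Let $\bY$ be the model of Proposition~\ref{prop:model}. Let $\bH\subset\pi_1\bY$ be the Zariski closure of the image of $\Gamma$.

\begin{lemma}\label{lem:image}
The image of $\Gamma$ in $\bH(\Q)$ is an arithmetic subgroup.
\end{lemma}

\begin{proof}
Let $T_{\bH}\subset T$ be the preimage of $\bH(\Q)$, so that $T_{\bH}\to\bH(\Q)$ is arithmetic. By Proposition~\ref{prop:surgery}(1), it suffices to show that $T^s\cap T_{\bH}$ has finite index in $T_{\bH}$.

Torsion is a homomorphism $T\to K_1(\Z\pi)$, and $T^s$ is the preimage of the image of $\pm\pi$. The map $K_1(\Z\pi)\to K_1(\C\pi)=\prod_\xi\C^\times$ has finite kernel \cite[Chapter 2]{Oliver}; here $\xi$ runs over the irreducible representations of $\pi$. As $\C\pi$ is semisimple, the image of the torsion of $\phi$ has coordinates
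\[\delta_\xi(\phi)=\prod_i\det\big(\phi_*\mid\mathrm{Hom}_\pi(\xi,H_i(X;\C))\big)^{(-1)^i}.\]
By Proposition~\ref{prop:model}(2), each $\delta_\xi$ is an algebraic character of $\pi_1\bY$, defined over $\C$. It takes finitely many values on $\Gamma$, hence also on $\bH$. So the torsion takes finitely many values on $T_{\bH}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Assume first that $d\geq6$, and write $\Lambda=\Lambda_{d+2}$.

\smallskip
\noindent\emph{Step 1: an algebraic group.} Let $\bY_{\bH}(R)$ be the cover of $\bY(R)$ with fundamental group $\bH(R)$. The projection $p$ of Proposition~\ref{prop:pseudo} commutes with $\Gamma$, hence with $\bH$. So $p\mathbf c$ is a natural section of a bundle over $\bY_{\bH}(R)$ with fibre $K(W^-\otimes R,2)$.

Let $\bY'(R)$ be the space of points $y\in\bY_{\bH}(R)$ with a path from $p\mathbf c(y)$ to zero. By Theorem~\ref{thm:DWW} and Proposition~\ref{prop:trace}, the Lefschetz class has a preferred null-homotopy over $B$. It provides a lift $B\to\bY'(\Q)$, which we use to point $\bY'$. The fibre of $\bY'(R)\to\bY_{\bH}(R)$ is $K(W^-\otimes R,1)$, so $\mathbf G=\pi_1\bY'$ is an algebraic group by Lemma~\ref{lem:fibration}(1).

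Let $\Pi$ be the fundamental group of the fibre of $B\to B_\ell$. By the definition of $\tau$, the map induced on fundamental groups of fibres is $p\theta$, up to a sign that we ignore. We get a commutative diagram with exact rows
\[\begin{tikzcd}
\pi_2B_\ell\rar{\partial}\dar&\Pi\rar\dar{p\theta}&\Gamma\rar\dar{\rho}&T_{\bH}\dar\\
\pi_2\bY(\Q)\rar&W^-\rar&\mathbf G(\Q)\rar&\bH(\Q)
\end{tikzcd}\]
whose outer vertical maps are arithmetic. The morphism $\mathbf G\to\bH$ is surjective. Its kernel is the vector group $\mathbf N$ with $\mathbf N(\Q)=W^-/D$, where $D$ is the span of $p\theta\partial(\pi_2B_\ell)$.

\smallskip
\noindent\emph{Step 2: the fibre.} There is an exact sequence $\Omega\to\Pi\to\widetilde\Pi\to1$. By Propositions~\ref{prop:surgery}(2) and~\ref{prop:pseudo}, the homomorphism
\[(p\theta,\nu)\colon\Pi\lra W^-\oplus\Lambda\]
is arithmetic. Since $\nu\partial=0$, it induces an arithmetic homomorphism
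\begin{equation}\label{eq:fibre}
(\rho,\nu)\colon\Delta_0\lra\mathbf N(\Q)\oplus\Lambda,
\end{equation}
where $\Delta_0=\Pi/\mathrm{im}\,\partial$ is the kernel of $\Gamma\to T$. Moreover, $\nu$ is invariant under conjugation by $\Gamma$. The kernel $\Delta$ of $\Gamma\to\bH(\Q)$ contains $\Delta_0$ with finite index. In particular, $\Delta$ is polycyclic-by-finite.

\smallskip
\noindent\emph{Step 3: the image of $\rho$.} By \eqref{eq:fibre}, the group $\rho(\Gamma)\cap\mathbf N(\Q)=\rho(\Delta)$ is a lattice. By Lemma~\ref{lem:image}, the image of $\rho(\Gamma)$ in $\bH(\Q)$ is arithmetic. So $\rho(\Gamma)$ is an arithmetic subgroup of $\mathbf G(\Q)$ by Lemma~\ref{lem:borel}.

\smallskip
\noindent\emph{Step 4: the kernel of $\rho$.} Let $Z=\ker\rho$. The subgroup $Z_0=Z\cap\Delta_0$ is normal in $\Gamma$ and has finite index in $Z$. By \eqref{eq:fibre}, $\nu\colon Z_0\to\Lambda$ is arithmetic. Composing $\nu$ with the transfer from $Z$ to the abelianisation of $Z_0$ gives a conjugation-invariant homomorphism $Z\to\Lambda$ that restricts to $[Z:Z_0]\cdot\nu$. Its kernel $Z_1$ is a finite normal subgroup of $\Gamma$, and its image is a lattice. We obtain a central extension
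\[1\lra\Z^{r(d,\pi,w)}\lra\Gamma/Z_1\lra\rho(\Gamma)\lra1.\]
This proves the main assertion for $d\geq6$.

\smallskip
The same argument, with $\widetilde B$ in place of $B$ and with $W^-=0$, uses no pseudoisotopy theory. It proves the assertion for $\widetilde\Gamma$ whenever $d\geq5$. If $d=5$ and $\pi$ is trivial, then $\Gamma=\widetilde\Gamma$ by Cerf's theorem \cite{Cerf}, in the form stated in \cite[Theorem 4.1]{Kupers}. Finally, finite type is preserved by extensions and by commensurability up to finite kernel \cite[Proposition 2.5]{DDK}.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:B}}
The idea is as follows. Signatures of local systems give several independent classes in the second cohomology of an arithmetic quotient of the mapping class group. By Lemma~\ref{lem:signature}, they become dependent in the mapping class group itself. By Lemma~\ref{lem:split}, this cannot happen for an arithmetic group.

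Since $r(d,\pi,w)>0$, the dimension is even, say $d=2n$ with $n\geq3$. Choose a smooth $(2n+1)$-dimensional handlebody with handles of index $\leq2$, fundamental group $\pi$, and orientation character $w$. The inclusion of its boundary $M_0$ is $(2n-2)$-connected. So $M_0$ has the same $\pi$ and $w$, and the $n$th homology of its universal cover vanishes. We will show that
\[M_g=M_0\mathbin{\#}\#^g(S^n\times S^n)\]
is as required when $g$ is large. Let $M$ be the complement of an open disc in $M_g$.

The $\Q\pi$-module $H=H_n(X;\Q)$ is free on a basis $e_1,f_1,\ldots,e_g,f_g$ which is hyperbolic for the $(-1)^n$-hermitian intersection form. Let $\mathbf U$ be the isometry group of this form. It is reductive, and we let $\mathbf S$ be the adjoint quotient of its identity component. By Proposition~\ref{prop:model}(2) and Zariski density, the action on $H$ defines a morphism $\bH\to\mathbf U$.

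\begin{lemma}\label{lem:big}
For $g\geq3$, the identity component of $\bH$ surjects onto $\mathbf S$.
\end{lemma}

\begin{proof}
Let $\mathfrak h\subset\mathfrak u$ be the Lie algebras of the image of $\bH$ and of $\mathbf U$. The manifold $M$ contains a copy of $W_{g,1}=\#^g(S^n\times S^n)\setminus\mathrm{int}\,D^{2n}$. Its diffeomorphisms relative to the boundary realise a subgroup of finite index in $\mathrm{Sp}_{2g}(\Z)$ or $\mathrm O_{g,g}(\Z)$, according to the parity of $n$ \cite{Kreck}. So $\mathfrak h$ contains the standard copy of $\mathfrak{sp}_{2g}$ or $\mathfrak{so}_{g,g}$.

Rerouting the arc that leads to the $i$th summand around a loop $\gamma\in\pi$ gives another copy of $W_{g,1}$, in which $(e_i,f_i)$ is replaced by $(\gamma e_i,w(\gamma)\gamma f_i)$. So $\mathfrak h$ also contains the conjugates of the standard Lie algebra by these diagonal isometries.

The non-zero weights of the diagonal torus $\mathbb G_m^g$ on $\mathfrak u$ are among $\pm\epsilon_i\pm\epsilon_j$, for $i\neq j$, and $\pm2\epsilon_i$. Each weight space of the first kind is a copy of $\Q\pi$, and the conjugates provide all its basis elements up to sign. Brackets of these spaces fill the weight spaces of the second kind. The non-zero weight spaces generate an ideal, which for $g\geq3$ meets every simple factor of $[\mathfrak u,\mathfrak u]$. Hence $\mathfrak h\supset[\mathfrak u,\mathfrak u]$.
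\end{proof}

Next we describe the signature classes. Let $J$ be the set of simple factors of $\R\pi$ which are preserved by the involution, and over which Morita theory identifies $(-1)^{n+1}$-hermitian forms with hermitian forms over a division algebra $D_j\in\{\R,\C,\mathbb H\}$ with its standard conjugation. The remaining factors contribute only torsion to the Witt group. So the signatures over the $D_j$ give an isomorphism $L_{2n+2}\otimes\Q\cong\Q^J$.

For $j\in J$, the $j$th part of $H\otimes\R$ corresponds to a hyperbolic skew-hermitian space $H_j$ over $D_j$. Its isometry group $U_j$ is of the form $\mathrm{Sp}_{2m}(\R)$, $\mathrm U(m,m)$, or $\mathrm{SO}^*(4m)$. It is a direct factor of $\mathbf U(\R)$ and has compact centre.

We apply Meyer's signature theorem \cite{Meyer} to the real symplectic space underlying $H_j$. It gives a continuous cohomology class $\mu_j\in H^2_c(U_j;\R)$ such that
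\[\mathrm{sign}\,H^1(\Sigma;H_j)=\langle\mu_j,[\Sigma]\rangle\]
for every flat $U_j$-bundle over a closed oriented surface $\Sigma$. Meyer's class is a non-zero multiple of the first Chern class. So $\mu_j$ is non-zero, as one sees by restricting to the subgroup $\mathrm{SL}_2(\R)$ acting on one hyperbolic plane. Since the centre of $U_j$ is compact, $\mu_j$ comes from the adjoint group. Thus the $\mu_j$ define linearly independent classes in $H^2_c(\mathbf S(\R)^\circ;\R)$.

Every $\Q$-simple factor of $\mathbf S$ has $\Q$-rank at least $g$. By Borel's theorem \cite{BorelStable}, for $g$ large $H^2_c(\mathbf S(\R)^\circ;\R)$ therefore injects into the second real cohomology of every arithmetic subgroup contained in $\mathbf S(\R)^\circ$. We fix such a $g$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Suppose that $\Gamma$, or $\widetilde\Gamma$, is commensurable up to finite kernel with an arithmetic group. By Section~\ref{sec:proofA}, it maps to $\bH(\Q)$ with arithmetic image and polycyclic-by-finite kernel. Pass to the preimage of the identity component of $\bH$. By Lemmas~\ref{lem:big} and~\ref{lem:split}, we find a subgroup $\Gamma'$ that maps with finite kernel onto an arithmetic subgroup of $\mathbf S(\Q)$, which we may take to lie in $\mathbf S(\R)^\circ$. By our choice of $g$, the classes $\mu_j$ are linearly independent in $H^2(\Gamma';\R)$.

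Every class in $H_2(\Gamma';\Z)$ is represented by a map $\Sigma\to B\Gamma'$ from a closed oriented surface. Its composite to $B\widetilde\Gamma$ lifts to $\widetilde B$, because $\widetilde B\to B\widetilde\Gamma$ is $2$-connected. The lift classifies a block bundle over $\Sigma$ with fibre $M$ and trivialised boundary. Gluing in $\Sigma\times D^{2n}$ gives a closed $(2n+2)$-manifold $E$ with a map to $B\pi$ and a $w$-twisted orientation.

The $\pi$-cover $\widetilde E$ is equivariantly homotopy equivalent to a fibration over $\Sigma$ whose fibre is the universal cover of $M_g$. Consider the Serre filtration $F^2\subset F^1\subset H^{n+1}(\widetilde E;\R)$. The submodule $F^2$ is isotropic, its orthogonal complement is $F^1$, and $F^1/F^2=H^1(\Sigma;H^\vee\otimes\R)$ with the form given by the cup product. Passing to $F^1/F^2$ does not change the Witt class. Hence, up to signs independent of $\Sigma$,
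\[\sigma(E)=\big(\langle\mu_j,[\Sigma]\rangle\big)_{j\in J}\in\Q^J.\]

By Lemma~\ref{lem:signature}(1), this vector lies in $I_{2n+2}$, a subspace of codimension $r(d,\pi,w)>0$. So some non-trivial linear combination of the $\mu_j$ vanishes on all of $H_2(\Gamma';\Z)$. This is a contradiction.

Thus neither $\Gamma$ nor $\widetilde\Gamma$ is commensurable up to finite kernel with an arithmetic group. By the reduction at the start of this section, the same holds for the groups of isotopy and pseudoisotopy classes of homeomorphisms of $M_g$.
\end{proof}

\subsection{Proofs of the remaining statements}
The assertions about pseudoisotopy classes of homeomorphisms in Remark~\ref{rem:main}(iii) were proved along with the two theorems.

Let $M$ be smooth of dimension $d\geq5$. Smoothing theory \cite[Essay V]{KS} identifies $\Homeo_\partial(M)/\mathrm{Diff}_\partial(M)$ with a union of components of a space of sections with fibre $\Top(d)/\mathrm O(d)$. The same holds for the block version, with fibre $\Top/\mathrm O$. These fibres have finite homotopy groups in degrees $\leq d+1$. So the forgetful maps on isotopy classes and on pseudoisotopy classes have finite kernel and image of finite index, as in \cite[Section 4.3]{Kupers}. The PL case is identical. This completes the proof of Remark~\ref{rem:main}(iii).

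\begin{proof}[Proof of Corollary~\ref{cor:C}]
Under these hypotheses, the homotopy groups of the two classifying spaces are finitely generated in degrees $\geq2$, by the variants of \cite[Theorem A]{BKK} for manifolds with boundary and for homeomorphisms given in \cite[Section 5]{BKK}. Their fundamental groups are of finite type by Theorem~\ref{thm:A} and Remark~\ref{rem:main}(iii). A connected space with these two properties is of finite type \cite[Proposition 2.9]{DDK}.
\end{proof}

\end{document}
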